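\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tal}{\widetilde{\alpha}}
\newcommand{\al}{\alpha}
\newcommand{\vph}{\varphi}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\mo}{mod}

\begin{document}

\title{Asymptotic abelianness of factors and the flow of weights}
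\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no factor of type III$_0$ is asymptotically abelian in the sense of Sakai. It follows that the non-trivial asymptotically abelian hyperfinite factors are exactly those of type II$_1$ and III$_\lambda$, $0<\lambda\leq1$. When the commutators are only required to vanish weakly, we characterize the property for every factor with separable predual, in terms of the flow of weights and the Connes--Takesaki module. In this case type III$_0$ does occur.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide which factors can be moved by automorphisms so as to commute with themselves in the limit. A factor $M$ is \emph{asymptotically abelian} if there are $\al_n\in\Aut(M)$ such that $[\al_n(a),b]\to0$ strongly for all $a,b\in M$. It is \emph{weakly asymptotically abelian} if this holds for the $\sigma$-weak topology.

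S.~Sakai took the notion from statistical mechanics and used it to distinguish type II$_1$ factors \cite{Sa}. The question of which infinite factors have the property was taken up soon afterwards. P.~Willig excluded type I$_\infty$ \cite{Wi}, and M.~S.~Glaser excluded type II$_\infty$ and a type III factor of Puk\'anszky \cite{Gl}. W.~M.~Ching and Willig found a continuum of type III factors without the property \cite{ChW}. On the other hand, A.~Connes and E.~J.~Woods showed that infinite asymptotically abelian factors exist \cite{CW}. To our knowledge, type III$_0$ has remained undecided, and with it the list of the asymptotically abelian hyperfinite factors.

More is known in the presence of an invariant state. For asymptotically abelian $C^*$-dynamical systems with an invariant factor state, E.~St\o rmer related the type to the spectrum of the modular operator \cite{St}. In the opposite direction, the free independence theorems of S.~Popa \cite{Po} and of C.~Houdayer and Y.~Isono \cite{HI} give weakly asymptotically abelian sequences of inner automorphisms whenever some faithful normal state has an irreducible centralizer. Since the solution of the bicentralizer problem by Houdayer and A.~Marrakchi \cite{HM}, this covers all factors of type II$_1$ and III$_\lambda$, $0<\lambda\leq1$. A type III$_0$ factor has no such state.

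Our result is as follows (Theorems \ref{thm:strong} and \ref{thm:weak}, Corollaries \ref{cor:semifinite}, \ref{cor:inner} and \ref{cor:McDuff}). We write $T(M)$ for Connes' $T$-invariant and $\mo$ for the Connes--Takesaki module.

\begin{mthm}
Let $M\neq\C$ be a factor with separable predual.
\begin{enumerate}
\item If $M$ is asymptotically abelian, then it is of type II$_1$ or III$_\lambda$ with $0<\lambda\leq1$. The converse holds when $M$ is hyperfinite.
\item $M$ is weakly asymptotically abelian if and only if it is of type II$_1$, or it is of type III and satisfies the following:
\begin{enumerate}
\item the flow of weights has an invariant probability measure $\mu$ in its measure class,
\item $T(M)=t_0\Z$ for some $t_0\geq0$,
\item $\mo(\Aut(M))$ is weakly mixing on the orthogonal complement in $L^2(\mu)$ of the eigenfunctions of the flow.
\end{enumerate}
For McDuff factors, and so for hyperfinite ones, {\upshape(c)} follows from {\upshape(a)}.
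\end{enumerate}
\end{mthm}

For example, the hyperfinite type III$_0$ factor whose flow of weights is a Bernoulli flow is weakly asymptotically abelian but not asymptotically abelian. The one whose flow is an irrational flow on the $2$-torus has neither property.

We now describe the proof. The definition gives no control on the states $\vph\circ\al_n$. In Section 2 we show that they nevertheless form a relatively weakly compact set. This also implies that a weakly asymptotically abelian group action on a factor always has an invariant normal state. For an asymptotically abelian sequence, compactness lets us embed $M$ in a corner of $M'\cap M^\omega$, and (1) follows. In Section 3 we pass to the canonical extensions of the $\al_n$. Their limit, averaged along the flow of weights, is an integral operator on the center of the core, and this leads to (a), (b) and (c). Section 4 proves the converse. Inner automorphisms push $M$ into an abelian subalgebra built from the flow of weights, and automorphisms with non-trivial module then mix that subalgebra.

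Our main tools are the ultraproduct theory of Ando and Haagerup \cite{AH}, the comparison of weights \cite{CT}, and the classification of states by Haagerup and St\o rmer \cite{HS}. The new statements are the necessary conditions in type III and the construction in type III$_0$. The other cases of existence are known, and we include short proofs. We have not been able to consult the note \cite{CW}, and no argument below depends on it.

\section{Asymptotically abelian sequences of automorphisms}

Throughout, $M$ is a factor with separable predual, acting standardly on $L^2(M)$. Its unitary group is $U(M)$, and $\omega$ is a free ultrafilter on $\N$. For $\rho\in M_*$ and a projection $q$, we write $q\rho q$ for the functional $x\mapsto\rho(qxq)$. For a normal state $\vph$ we put $\|x\|_\vph=\vph(x^*x)^{1/2}$, and we denote its support by $s(\vph)$ and its centralizer by $M_\vph$.

\subsection{Weak compactness of orbits}

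\begin{defn}
A sequence $(\al_n)$ in $\Aut(M)$ is \emph{asymptotically abelian} (resp.\ \emph{weakly asymptotically abelian}) if $[\al_n(a),b]\to0$ strongly (resp.\ $\sigma$-weakly) for all $a,b\in M$.
\end{defn}

If $(\al_n)$ is weakly asymptotically abelian, then every $\sigma$-weak cluster point of $(\al_n(a))_n$ is a scalar. Hence
\begin{equation}\label{eq:null}
\rho\circ\al_n\to0\ \text{weakly}\quad\text{for all }\rho\in M_*\text{ with }\rho(1)=0.
\end{equation}

We use Akemann's criterion (\cite{Ak}, \cite[Theorem III.5.4]{Ta1}). For a bounded set $\mathcal K\subset M_*$, the following are equivalent:
\begin{enumerate}
\item[(W1)] $\mathcal K$ is relatively weakly compact;
\item[(W2)] $\sup_{\rho\in\mathcal K}|\rho(p_k)|\to0$ for every orthogonal sequence of projections $(p_k)$;
\item[(W3)] $\sup_{\rho\in\mathcal K}|\rho(x_k)|\to0$ for every bounded sequence $(x_k)$ tending to $0$ strongly*.
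\end{enumerate}

\begin{lem}\label{lem:dom}
Let $\mathcal K$ be a relatively weakly compact set of normal states, and let $\vph$ be a faithful normal state. For each $\vep>0$ there is $C>0$ such that every $\psi\in\mathcal K$ satisfies $\psi\leq C\vph+\rho$ for some $\rho\in M_*^+$ with $\|\rho\|\leq\vep$.
\end{lem}
\begin{proof}
By (W3), there is $C$ such that $\psi(p)\leq\vep$ for all $\psi\in\mathcal K$ and all projections $p$ with $\vph(p)\leq1/C$. Let $\rho$ be the positive part of $\psi-C\vph$ and $p$ its support. Then $C\vph(p)\leq\psi(p)\leq1$, so $\|\rho\|\leq\psi(p)\leq\vep$.
\end{proof}

The next lemma says that a corner on which normal states cannot be told apart must be small.

\begin{lem}\label{lem:corner}
Suppose that $M$ is infinite dimensional. Let $q_k\in M$ be projections such that $\|q_k\rho q_k\|\to0$ for all $\rho\in M_*$ with $\rho(1)=0$. Then $q_k\to0$ strongly.
\end{lem}
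\begin{proof}
We regard $L^2(M)$ as Haagerup's $L^2$-space \cite{Te}. Let $\vph$ be a faithful normal state and $\xi\in L^2(M)_+$ its vector. Since $M$ contains a diffuse abelian subalgebra, there is $u\in U(M)$ with $\vph(u^j)=0$ for all $j\neq0$. Put $\rho_{ij}(x)=\vph(u^{-j}xu^i)$. Then $\rho_{ij}-\delta_{ij}\vph$ vanishes at $1$.

Fix $m\in\N$. We write $q$ for $q_k$, and $o(1)$ refers to $k\to\infty$. For $1\leq i\leq m$, let $qu^i\xi=v_i\zeta_i$ be the polar decomposition, with $v_i\in M$ and $\zeta_i\in L^2(M)_+$. By assumption,
\[
\|\zeta_i\|^2=\rho_{ii}(q)=\vph(q)+o(1),
\]
\[
\langle\zeta_i,\zeta_j\rangle=\rho_{ij}(qv_jv_i^*q)=o(1)\quad\text{for }i\neq j.
\]
We have $\zeta_i^2=\xi u^{-i}qu^i\xi\leq\xi^2$. The square root is operator monotone, so $\zeta_i\leq\xi$, and hence $\langle\zeta_i,\xi\rangle\geq\|\zeta_i\|^2$. With $S=\sum_i\|\zeta_i\|^2$ we obtain
\[
S^2\leq\Big\langle\sum_i\zeta_i,\xi\Big\rangle^2\leq\Big\|\sum_i\zeta_i\Big\|^2=S+o(1).
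\]
Since $S=m\vph(q)+o(1)$, this gives $\limsup_k\vph(q_k)\leq1/m$. As $m$ is arbitrary, $\vph(q_k)\to0$.
\end{proof}

\begin{prop}\label{prop:compact}
Let $M\neq\C$ and let $(\al_n)$ be weakly asymptotically abelian. Then $\{\psi\circ\al_n\}_n$ is relatively weakly compact for every normal state $\psi$. Along a subsequence, there is a normal state $\chi$ such that
\begin{equation}\label{eq:limit}
\al_n(a)\to\chi(a)1\quad\sigma\text{-weakly for all }a\in M.
\end{equation}
\end{prop}
\begin{proof}
If $M$ were finite dimensional, a cluster point of $(\al_n)$ would be an automorphism with range $\C$. So $M$ is infinite dimensional.

Suppose that $\{\psi\circ\al_n\}_n$ fails (W2). Then there are orthogonal projections $p_k$, indices $n_k$ and $c>0$ such that $q_k=\al_{n_k}(p_k)$ satisfies $\psi(q_k)\geq c$. Let $\rho\in M_*$ with $\rho(1)=0$. By \eqref{eq:null}, the set $\{\rho\circ\al_n\}_n$ is relatively weakly compact. Any sequence of contractions $x_k\in p_kMp_k$ tends to $0$ strongly*, so (W3) gives
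\[
\|q_k\rho q_k\|=\sup\{|\rho(\al_{n_k}(x))|\mid x\in p_kMp_k,\ \|x\|\leq1\}\to0.
\]
This contradicts Lemma \ref{lem:corner}.

By the Eberlein--\v Smulian theorem, a subsequence of $(\psi\circ\al_n)$ converges weakly to a normal state $\chi$. By \eqref{eq:null}, the same subsequence and the same limit work for every normal state, which is \eqref{eq:limit}.
\end{proof}

\subsection{Semifinite factors and group actions}

We first obtain the theorems of Willig and Glaser on types I$_\infty$ and II$_\infty$, under the weak hypothesis.

\begin{cor}\label{cor:semifinite}
A weakly asymptotically abelian semifinite factor $M\neq\C$ is of type II$_1$.
\end{cor}
\begin{proof}
We have seen that $M$ is infinite dimensional. Suppose that its trace $\Tr$ is infinite. Take $(\al_n)$ and $\chi$ as in \eqref{eq:limit}, and a finite projection $p$ with $\chi(p)>0$. By lower semicontinuity, $\Tr(\al_n(p))\to\infty$. Since $\al_n$ scales $\Tr$, we get $\Tr(\al_n^{-1}(p))\to0$, so $\al_n^{-1}(p)\to0$ strongly. But $(\chi\circ\al_n)(\al_n^{-1}(p))=\chi(p)$, contradicting (W3).
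\end{proof}

The following may be compared with the results of Krengel and Sucheston on completely mixing transformations \cite{KS}.

\begin{cor}
Let $\al$ be a continuous action of a second countable, locally compact, non-compact group on $M$. Suppose that $[\al_g(a),b]\to0$ $\sigma$-weakly as $g\to\infty$ for all $a,b\in M$. Then $\al$ has a unique invariant normal state $\chi$. It is faithful, and $\al_g(a)\to\chi(a)1$ $\sigma$-weakly as $g\to\infty$.
\end{cor}
\begin{proof}
Every sequence in the group has a subsequence which converges or tends to infinity. By Proposition \ref{prop:compact}, the orbit of a normal state is therefore relatively weakly compact. The Ryll-Nardzewski theorem gives an invariant state $\chi$ in its closed convex hull. By \eqref{eq:null}, $\al_g(a)\to\chi(a)1$, which also proves uniqueness. Taking $a=s(\chi)$, which is invariant, we get $s(\chi)=1$.
\end{proof}

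\subsection{Asymptotically abelian factors}

We recall some facts from \cite[\S3, Theorem 4.1, Lemma 4.14]{AH}. Fix a faithful normal state $\vph$. Bounded sequences $(x_n)$ in $M$ act on the Hilbert space ultrapower $L^2(M)_\omega$. Let $\mathcal M$ be the von Neumann algebra that they generate, and regard $M$ as the constant sequences. Let $\vph_\omega$ be the vector state on $\mathcal M$ with $\vph_\omega((x_n))=\lim_\omega\vph(x_n)$, and let $p$ be its support. Then $p$ commutes with $M$, and the inclusion $Mp\subset p\mathcal Mp$ is isomorphic to the inclusion of $M$ in its Ocneanu ultrapower $M^\omega$. The modular group of the faithful state $\vph^\omega$ on $M^\omega$ is obtained by applying $\sigma^\vph_t$ to representing sequences. The same holds for the averages $\sigma_f=\int f(t)\sigma_t\,dt$, $f\in L^1(\R)$.

\begin{lem}\label{lem:embed}
If $M$ is asymptotically abelian, then there is a non-zero $*$-homomorphism from $M$ into $M'\cap M^\omega$.
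\end{lem}
\begin{proof}
We may assume $M\neq\C$. Let $(\al_n)$ be asymptotically abelian, and let $U_n$ be a unitary on $L^2(M)$ implementing $\al_n$. Define an isometry $V\colon L^2(M)\to L^2(M)_\omega$ and a $*$-homomorphism $\pi\colon M\to\mathcal M$ by
\[
V\eta=(U_n^*\eta)_n,\qquad\pi(b)=(\al_n^{-1}(b))_n.
\]
Let $\eta$ be a unit vector and $\vep>0$. By Proposition \ref{prop:compact} and Lemma \ref{lem:dom}, there is $C$ such that
\[
\langle xV\eta,V\eta\rangle=\lim_{n\to\omega}\langle\al_n(x_n)\eta,\eta\rangle\leq C\vph_\omega(x)+\vep
\]
for every sequence $x=(x_n)$ of positive contractions. By Kaplansky's density theorem, $\langle xV\eta,V\eta\rangle\leq C\vph_\omega(x)+\vep$ holds for all positive contractions $x\in\mathcal M$. Taking $x=1-p$, we see that $pV=V$.

Asymptotic abelianness gives, for $a,b\in M$,
\begin{equation}\label{eq:commute}
\pi(b)aV\eta=(U_n^*b\al_n(a)\eta)_n=(U_n^*\al_n(a)b\eta)_n=aVb\eta.
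\end{equation}
Let $q\in\mathcal M$ be the projection onto the closed span of $\mathcal M'MVL^2(M)$. Then $0\neq q\leq p$, and $q$ commutes with $M$. By \eqref{eq:commute}, $q$ also commutes with $\pi(M)$, and $\pi(M)q$ commutes with $M$. Thus $b\mapsto\pi(b)q$ is the required map.
\end{proof}

The next lemma is due to Ando and Haagerup \cite[\S5]{AH}. We include a short proof.

\begin{lem}\label{lem:finite}
If $M$ is of type III$_0$, then $M'\cap M^\omega$ is finite.
\end{lem}
\begin{proof}
Put $Q=M'\cap M^\omega$, which is invariant under $\sigma^{\vph^\omega}$. Let $t\neq0$. The Connes spectrum of $\sigma^\vph$ is $\{0\}$. Hence there are a non-zero projection $q\in M_\vph$ and $f\in L^1(\R)$ such that $\hat f(t)\neq0$ and $\sigma^\vph_f$ vanishes on $qMq$. For $x\in Q$, the element $y=\sigma_f^{\vph^\omega}(x)\in Q$ satisfies $yq=\sigma_f^{\vph^\omega}(qxq)=0$. The canonical expectation onto $M$ maps $Q$ to the scalars, so $\vph^\omega(y^*y)\vph(q)=\vph^\omega(y^*yq)=0$ and $y=0$. Therefore the Arveson spectrum of $\sigma^{\vph^\omega}$ on $Q$ is $\{0\}$, and $\vph^\omega$ is a faithful trace on $Q$.
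\end{proof}

\begin{thm}\label{thm:strong}
An asymptotically abelian factor $M\neq\C$ is of type II$_1$ or III$_\lambda$ with $0<\lambda\leq1$. The hyperfinite factors of these types are asymptotically abelian.
\end{thm}
\begin{proof}
A properly infinite algebra has no non-zero $*$-homomorphism into a finite one. Hence the first assertion follows from Corollary \ref{cor:semifinite} and Lemmas \ref{lem:embed} and \ref{lem:finite}.

Each hyperfinite factor in the second assertion is a tensor product, over $\Z$, of copies of one matrix algebra with one faithful state. Let $\al$ be the shift, $\xi$ the product vector and $M_0$ the algebraic tensor product. For $a\in M_0$ there are uniformly bounded $a_n'\in M'$ with $\al^n(a)\xi=a_n'\xi$. Therefore the convergence $[\al^n(a),b]\xi\to0$ extends from $b\in M_0$ to all $b\in M$. Next, $\|\al^n(x)y'\xi\|\leq\|y'\|\|x\xi\|$ for $y'\in M'$, so the maps $\al^n$ are strongly equicontinuous on bounded sets. By Kaplansky's theorem the convergence extends to all $a\in M$. Since $\xi$ is separating, $(\al^n)$ is asymptotically abelian.
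\end{proof}

\section{Canonical extensions and weak asymptotic abelianness}

In this section $M$ is of type III.

\subsection{The core and the flow of weights}

Our references are \cite{CT,Ta2,Te}. Let $\tM$ be the core of $M$, with dual action $\theta$ and trace $\tau$, so that $\tau\circ\theta_s=e^{-s}\tau$. Let $I(x)=\int_\R\theta_s(x)\,ds$ be the operator valued weight from $\tM$ to $M$. For $\vph\in M_*^+$, the $\tau$-measurable operator $h_\vph$ is defined by $\vph\circ I=\tau(h_\vph\,\cdot\,)$. It depends linearly on $\vph$, and
\[
\theta_s(h_\vph)=e^{-s}h_\vph,\qquad\tau(1_{(t,\infty)}(h_\vph))=\vph(1)/t\quad(t>0).
\]
Norm convergence of $\vph$ is equivalent to convergence of $h_\vph$ in measure. We put $e_\vph=1_{(1,\infty)}(h_\vph)$.

Let $Z$ be the center of $\tM$. The flow of weights is the ergodic flow $\theta|_Z$. The group $T(M)$ consists of its eigenvalues, that is, of those $t$ for which some $z\in U(Z)$ satisfies $\theta_s(z)=e^{-ist}z$ for all $s$. Such a $z$ is unique up to a scalar. Since $M$ is of type III with separable predual, $T(M)\neq\R$ \cite{C}. We denote by $A\subset Z$ the von Neumann algebra generated by the eigenfunctions.

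Each $\al\in\Aut(M)$ has a canonical extension $\tal\in\Aut(\tM)$. It commutes with $\theta$, preserves $\tau$, and satisfies $\tal(h_\vph)=h_{\vph\circ\al^{-1}}$. The module of $\al$ is $\mo(\al)=\tal|_Z$.

If $Z$ has a $\theta$-invariant normal state $\mu$, then $\mu$ is faithful and unique by ergodicity. All modules then preserve $\mu$ and $A$, so they act unitarily on
\[
H_c=L^2(Z,\mu)\ominus L^2(A,\mu).
\]

A unitary representation $\pi$ of a group is \emph{weakly mixing} if it has no non-zero finite dimensional invariant subspace. On a separable space, this holds if and only if $\pi(g_n)\to0$ weakly for some sequence $(g_n)$. Indeed, if $\pi$ is weakly mixing, then $\pi\otimes\bar\pi$ has no non-zero invariant vector. So $0$ lies in the closed convex hull of the orbit of any finite sum $\sum_i\xi_i\otimes\bar\xi_i$, and $\inf_g\sum_{i,j}|\langle\pi(g)\xi_i,\xi_j\rangle|^2=0$. The converse is clear.

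\begin{thm}\label{thm:weak}
Let $M$ be a type III factor and $G$ a group with $\Int(M)\subset G\subset\Aut(M)$. The following are equivalent:
\begin{enumerate}
\item $G$ contains a weakly asymptotically abelian sequence.
\item $Z$ has a $\theta$-invariant normal state, $T(M)=t_0\Z$ for some $t_0\geq0$, and $\mo(G)$ is weakly mixing on $H_c$.
\end{enumerate}
\end{thm}

We prove (1)$\Rightarrow$(2) in this section, and the converse in the next.

\subsection{The limit of the canonical extensions}

Fix $\al_n\in G$ and a normal state $\chi$ satisfying \eqref{eq:limit}. Define
\[
\Phi(x)=\lim_{n\to\omega}\tal_n(x),\qquad x\in\tM,
\]
where the limit is $\sigma$-weak. The map $\Phi$ is unital and completely positive. It commutes with $\theta$, maps $Z$ into $Z$, and satisfies $\Phi(a)=\chi(a)1$ for $a\in M$.

\begin{lem}\label{lem:normal}
The map $\Phi$ is normal.
\end{lem}
\begin{proof}
Let $\vph$ be a faithful normal state. Put $h_n=h_{\vph\circ\al_n}$ and $e_n=e_{\vph\circ\al_n}=\tal_n^{-1}(e_\vph)$. Let $\vep>0$. By Lemma \ref{lem:dom}, there are $C>0$ and $\rho_n\in M_*^+$ with
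\[
h_n\leq Ch_\vph+h_{\rho_n},\qquad\|\rho_n\|\leq\vep^2.
\]
Consider the projections
\[
P=1_{(\vep/C,\infty)}(h_\vph),\quad Q_n=1_{(\vep,\infty)}(h_{\rho_n}),\quad r_n=(1-P)\wedge(1-Q_n).
\]
Then $\tau(P)<\infty$ and $\tau(1-P-r_n)\leq\tau(Q_n)\leq\vep$. We also have $r_ne_nr_n\leq r_nh_nr_n\leq2\vep$. Since $\tau(e_n)=1$, this gives $\tau(e_nr_ne_n)\leq2\vep$. Hence $\|(1-P)e_n\|_2^2\leq3\vep$ for all $n$. For $0\leq x\leq1$ it follows that
\[
\tau(e_\vph\Phi(x))=\lim_{n\to\omega}\|x^{1/2}e_n\|_2^2\leq2\tau(PxP)+6\vep.
\]

Now let $x_i\downarrow0$ in $\tM$, and put $y=\inf_i\Phi(x_i)$. Applying the last estimate to $\theta_s(x_i)$, we get $\tau(e_\vph\theta_s(y))=0$ for all $s$. The projections $\theta_{-s}(e_\vph)$ increase to $1$ as $s\to\infty$, so $y=0$.
\end{proof}

For $K>1$, put $p_K=1_{[1/K,K]}(h_\chi)$, and define $\nu_K\in Z_*^+$ by $\nu_K(z)=\tau(h_\chi p_Kz)$.

\begin{lem}\label{lem:integral}
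One has $\Phi(p_K)\uparrow1$ as $K\to\infty$, and
\begin{equation}\label{eq:integral}
\int_\R\theta_s(\Phi(zp_K))\,ds=\nu_K(z)1\quad\text{for all }z\in Z_+.
\end{equation}
\end{lem}
\begin{proof}
We have $p_K\uparrow s(\chi)$ and $\Phi(s(\chi))=1$, so the first claim follows from normality. The element $I(zp_K)$ is bounded, because $I(p_K)=(2\log K)s(\chi)$. Since $\Phi$ is normal and commutes with $\theta$, the integral equals $\Phi(I(zp_K))=\chi(I(zp_K))1=\nu_K(z)1$.
\end{proof}

\subsection{The invariant measure}

Write $Z=L^\infty(X,m)$ for a standard probability space $(X,m)$, and $\theta_s(z)=z\circ F_s$ for a non-singular flow $F$. The proof of the next lemma adapts the classical argument of Weil and Mackey that a group with a quasi-invariant measure is locally compact.

\begin{lem}\label{lem:kernel}
Let $\kappa$ be a measurable map from $X$ to the normal states of $Z$, equipped with the norm topology. Suppose that for each $s$ one has $\kappa(F_sy)=\kappa(y)\circ\theta_s$ for almost every $y$. Then $Z$ has a $\theta$-invariant normal state, and the function $y\mapsto\kappa(y)(z)$ belongs to $A$ for every $z\in Z$.
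\end{lem}
\begin{proof}
Let $Y\subset Z_*$ be the support of the image measure $\kappa_*m$. It is invariant under the isometries $S_s\nu=\nu\circ\theta_s$. Fix $\nu_0\in Y$. The distance from $\kappa(y)$ to the orbit of $\nu_0$ is an invariant function of $y$ with essential infimum $0$. By ergodicity it vanishes, so $Y$ is the closure of that orbit. The pseudometric $\|S_s\nu_0-S_t\nu_0\|$ on $\R$ is translation invariant. Hence $Y$ is a Polish abelian group with unit $\nu_0$, and $S_s$ is the translation by $S_s\nu_0$. We write this group multiplicatively.

Let $\rho=\kappa_*\nu_0$, a probability measure on $Y$. For $g\in Y$, we claim that $\kappa_*g$ is the translate $g\rho$. This holds for $g=S_s\nu_0$ by equivariance, and it extends to all $g$ by testing against bounded continuous functions. Consequently
\[
\|g\rho-\rho\|\leq\|g-\nu_0\|.
\]
Take a compact set $L\subset Y$ with $\rho(L)>3/4$. If $\|g-\nu_0\|<1/2$, then $(g\rho)(L)>1/4$ and $(g\rho)(gL)>3/4$, so $g\in LL^{-1}$. Thus $Y$ is locally compact.

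By \cite[Theorem 9.1]{HR}, either $Y$ is compact, or $s\mapsto S_s\nu_0$ is a topological isomorphism from $\R$ onto $Y$. For every character $\gamma$ of $Y$, the function $\gamma\circ\kappa$ is an eigenfunction. The second case would therefore give $T(M)=\R$, so $Y$ is compact. The barycenter of its Haar measure is an invariant normal state. Finally, the continuous function $g\mapsto g(z)$ on $Y$ is a uniform limit of linear combinations of characters, which proves the last assertion.
\end{proof}

\begin{lem}\label{lem:measure}
The algebra $Z$ has a $\theta$-invariant normal state $\mu$, and $\Phi(Z)\subset A$.
\end{lem}
\begin{proof}
Let $E_Z$ be a normal conditional expectation from $\tM$ onto its center. Fix $\delta>0$, and define positive maps on $Z$ by
\[
\Phi_\delta(z)=\frac1\delta\int_0^\delta\theta_s(\Phi(z))\,ds,\qquad
\Psi_K(z)=\frac1\delta E_Z\Big(\int_0^\delta\theta_s(\Phi(zp_K))\,ds\Big).
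\]
For $z\geq0$, Lemma \ref{lem:integral} gives $\Psi_K(z)\uparrow\Phi_\delta(z)$ and $\Psi_K(z)\leq\delta^{-1}\nu_K(z)1$. Hence the form $(z,w)\mapsto\int\Psi_K(z)w\,dm$ is given by a measure on $X\times X$ dominated by $\delta^{-1}\nu_K\otimes m$. Its density with respect to $m\otimes m$ increases with $K\in\N$ to a function $k$, and
\[
\Phi_\delta(z)(y)=\int_Xk(x,y)z(x)\,dm(x).
\]
Since $\Phi_\delta$ is unital and commutes with $\theta$, the map $\kappa(y)=k(\cdot,y)m$ satisfies the assumptions of Lemma \ref{lem:kernel}. So $\mu$ exists, and $\Phi_\delta(Z)\subset A$. Letting $\delta\to0$, we get $\Phi(Z)\subset A$.
\end{proof}

\subsection{The eigenvalues}

\begin{lem}\label{lem:cyclic}
The subgroup $T(M)$ of $\R$ is discrete.
\end{lem}
\begin{proof}
Suppose that it is not. Fix $K$ such that $b=\Phi(p_K)\neq0$, and put $\bar b=\int_0^1\theta_s(b)\,ds\neq0$. Let $\vep>0$. Choose $N\geq3$ so that $\nu_K(q)\leq\vep$ for every projection $q\in Z$ with $\mu(q)\leq2/N$. Take continuous functions $g_1,\dots,g_N\colon\T\to[0,1]$, each supported in an arc of Haar measure $2/N$, with $\max_jg_j\geq1/2$ everywhere.

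Choose a non-zero $t\in T(M)$ so small that
\[
|g_j(e^{-ist}\zeta)-g_j(\zeta)|\leq\vep\quad\text{for all }j,\ s\in[0,1],\ \zeta\in\T.
\]
Let $z\in U(Z)$ be an eigenfunction for $t$. Its distribution under $\mu$ is rotation invariant, so $\nu_K(g_j(z))\leq\vep$. We have $\tal_n(z)=c_nz$ with $c_n\in\T$. Put $c=\lim_\omega c_n$. Then $\tal_n(g_j(z))\to g_j(cz)$ in norm along $\omega$, and so $\Phi(g_j(z)p_K)=g_j(cz)b$. Now \eqref{eq:integral} yields
\[
0\leq\int_0^1\theta_s(g_j(cz))\theta_s(b)\,ds\leq\vep,
\]
whence $\|g_j(cz)\bar b\|\leq2\vep$. There is a partition of unity by central projections $r_j\leq2g_j(cz)$. Therefore $\|\bar b\|=\max_j\|r_j\bar b\|\leq4\vep$. Since $\vep$ is arbitrary, this is a contradiction.
\end{proof}

\noindent$\bullet$ \textit{Proof of (1)$\Rightarrow$(2) in Theorem \ref{thm:weak}.}

By Proposition \ref{prop:compact} we may assume \eqref{eq:limit}. Lemmas \ref{lem:measure} and \ref{lem:cyclic} give the first two conditions. Let $z\in Z\cap H_c$. Then $\mo(\al_n)(z)\in H_c$ for all $n$, so $\Phi(z)\in A\cap H_c=\{0\}$. Since $Z\cap H_c$ is dense in $H_c$, the unitaries $\mo(\al_n)$ on $H_c$ tend weakly to $0$ along $\omega$. Hence $\mo(G)$ is weakly mixing on $H_c$.
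\hfill$\Box$

\section{Construction of weakly asymptotically abelian sequences}

\subsection{Type II$_1$ and type III$_\lambda$ cases ($0<\lambda\leq1$)}

\begin{lem}\label{lem:average}
Let $\vph$ be a faithful normal state on $M$, and let $P\subset M_\vph$ be a unital von Neumann subalgebra of type II$_1$. Let $E$ be the $\vph$-preserving expectation onto $P'\cap M$. Then there are $u_n\in U(P)$ such that $u_nxu_n^*\to E(x)$ $\sigma$-weakly for all $x\in M$.
\end{lem}
\begin{proof}
Let $\xi$ be the vector of $\vph$. Define a continuous unitary representation of $U(P)$ by $\pi(u)x\xi=uxu^*\xi$. By the mean ergodic theorem, the projection onto its fixed vectors is $x\xi\mapsto E(x)\xi$. It suffices to show that $\pi$ is weakly mixing on the complement of the fixed vectors.

Let $\pi_0$ be a finite dimensional subrepresentation of $\pi$. A Lie group has no small subgroups. Hence $\pi_0$ is trivial on the subgroup $U(pPp)+(1-p)$ whenever $p\in P$ is a projection with $\vph(p)$ small enough. Every $u\in U(P)$ lies in a diffuse abelian subalgebra of $P$, so it is a finite product of elements of such subgroups. Thus $\pi_0$ is trivial.
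\end{proof}

\begin{cor}\label{cor:inner}
Every factor of type II$_1$ or III$_\lambda$, $0<\lambda\leq1$, has a weakly asymptotically abelian sequence of inner automorphisms.
\end{cor}
\begin{proof}
There is a faithful normal state $\vph$ with $M_\vph'\cap M=\C$. In type II$_1$ we take the trace. In type III$_\lambda$, $0<\lambda<1$, we take a state whose modular group has period $2\pi/|\log\lambda|$ \cite[Th\'eor\`eme 4.2.6]{C}. In type III$_1$ the bicentralizer is trivial \cite[Theorem C]{HM}, so such a state exists by \cite[Theorem 3.1]{Ha}. In each case $M_\vph$ is a type II$_1$ factor, and we apply Lemma \ref{lem:average} to $P=M_\vph$.
\end{proof}

This proves (2)$\Rightarrow$(1) in Theorem \ref{thm:weak}, except in type III$_0$.

\subsection{Type III$_0$ case}

\subsubsection{A map from the flow of weights into $M$}

Let $\chi$ be a normal state. We have $I(h_\chi^{-1}e_\chi)=s(\chi)$, so
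\[
D_\chi(z)=I(h_\chi^{-1}e_\chi z)
\]
defines a normal positive contraction $D_\chi\colon Z\to M$. Let $B_\chi$ be the $\sigma$-weak closure of $D_\chi(Z)$. It plays the role of the algebraic bicentralizer of \cite{Ma}.

For $z\geq0$, put $k=h_\chi^{-1}e_\chi z$. Then $k^{1/2}$ lies in the centralizer of $\chi\circ I$, and $I(k^{1/2})$ is bounded. Hence $\chi(I(yk))=\chi(I(k^{1/2}yk^{1/2}))$ for $y\in M$, that is,
\begin{equation}\label{eq:D}
\chi(yD_\chi(z))=\tau(e_\chi zy)\quad\text{for all }y\in M,\ z\in Z.
\end{equation}
Directly from the definition, we also have
\begin{equation}\label{eq:Dcov}
\al(D_\chi(z))=D_{\chi\circ\al^{-1}}(\mo(\al)(z))\quad\text{for all }\al\in\Aut(M).
\end{equation}

\begin{lem}\label{lem:Dcont}
If normal states $\chi_n$ converge to $\chi$ in norm, then for every $y\in M$,
\[
\sup_{\|z\|\leq1}|\chi(yD_{\chi_n}(z))-\chi(yD_\chi(z))|\to0.
\]
\end{lem}
\begin{proof}
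We have $h_{\chi_n}\to h_\chi$ in measure, hence in the strong resolvent sense. Since $1$ is not an eigenvalue of $h_\chi$, it follows that $e_{\chi_n}\to e_\chi$ strongly. All these projections have trace $1$, so
\[
\|e_{\chi_n}-e_\chi\|_1^2\leq4\|e_{\chi_n}-e_\chi\|_2^2=8-8\tau(e_\chi e_{\chi_n})\to0.
\]
By \eqref{eq:D}, the supremum is at most $\|y\|(\|\chi_n-\chi\|+\|e_{\chi_n}-e_\chi\|_1)$.
\end{proof}

We now use a discrete decomposition $M=N\rtimes\Z$ of the type III$_0$ factor $M$ \cite{C}. Here $N$ is of type II$_\infty$ with a trace $\tau_0$, and $N'\cap M=Z(N)$. The implementing unitary $U$ satisfies $\tau_0\circ\Ad U=\tau_0(e^{-r}\,\cdot\,)$, where $r$ is affiliated with $Z(N)$ and bounded below by a positive constant. Let $\psi$ be the dual weight of $\tau_0$. By the comparison theory of weights (\cite{CT}, \cite[\S XII.4]{Ta2}), every faithful normal state has the form $x\mapsto\psi(kvxv^*)$. Here $v\in M$ is an isometry, $k\in N_+$ has support $q=vv^*$, and $k=e^{-\ell}q$ with $0<\ell\leq r$ on $q$.

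\begin{lem}\label{lem:bicent}
Let $\chi$ be a faithful normal state on a type III$_0$ factor $M$, and let $\vep>0$. Then there are a faithful normal state $\vph$ and a unital type II$_1$ subalgebra $P\subset M_\vph$ such that $\|\vph-\chi\|<\vep$ and $P'\cap M\subset B_\chi$.
\end{lem}
\begin{proof}
Conjugating by $v$, we may work with the state $\chi=\psi(k\,\cdot\,)$ and the corner $qMq$.

Let $h_\psi$ be the density of $\psi\circ I$ with respect to $\tau$. We identify the algebra generated by $N$ and $h_\psi$ with $N\otimes L^\infty(\R)$, so that $h_\psi$ is the function $e^s$. Then $h_\chi=e^{s-\ell}q$, and $I$ is integration in $s$. Since $U^*h_\psi U=e^{-r}h_\psi$, the unitary $U$ normalizes $Z(N)\otimes L^\infty(\R)$. Put
\[
f=1_{\{s\geq0\}}-U^*1_{\{s\geq0\}}U=1_{\{0\leq s<r\}}.
\]
The projections $U^nfU^{-n}$, $n\in\Z$, form a partition of unity.

Let $b\in Z(N)$, and let $g$ be a bounded continuous function on $\R$. The element
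\[
z=\sum_{n\in\Z}U^n(b\otimes g)fU^{-n}\in Z(N)\otimes L^\infty(\R)
\]
commutes with $N$, $h_\psi$ and $U$, so it lies in $Z$. It satisfies $z(s)=bg(s)$ on $\{0\leq s<r\}$. We compute in the abelian algebra generated by $Z(N)$, $k$ and $h_\psi$. There $D_\chi(z)=q\int_\ell^\infty e^{\ell-s}z(s)\,ds$, and for $\delta>0$,
\[
\frac1\delta\big(e^\delta D_\chi(\theta_\delta(z))-D_\chi(z)\big)=\frac q\delta\int_{\ell-\delta}^\ell e^{\ell-s}z(s)\,ds.
\]
Since $0<\ell\leq r$, the right-hand side tends to $bg(\ell)q$ boundedly and almost everywhere as $\delta\to0$. Hence $B_\chi$ contains the von Neumann subalgebra of $qMq$ generated by $Z(N)q$ and $k$.

Let $0<c<1$. Put $q_i=1_{[c^{i+1},c^i)}(k)$ for $i\geq0$, and $k'=\sum_ic^iq_i$. Then $\sum_iq_i=q$, $\tau_0(q_i)<\infty$ and $k\leq k'\leq k/c$. If $c$ is close to $1$, the state $\vph=\psi(k'\,\cdot\,)/\tau_0(k')$ is within $\vep$ of $\chi$. Its centralizer contains the type II$_1$ algebra $P=\bigoplus_iq_iNq_i$, and
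\[
P'\cap qMq=\bigoplus_i(N'\cap M)q_i=\bigoplus_iZ(N)q_i\subset B_\chi.\qedhere
\]
\end{proof}

\subsubsection{Choice of the state}

For a normal state $\chi$, put $\hat\chi=\tau(e_\chi\,\cdot\,)|_Z=\chi\circ D_\chi$. We use the main theorem of Haagerup and St\o rmer \cite{HS}. For normal states on a type III factor, it says that
\begin{equation}\label{eq:HS}
\inf_{u\in U(M)}\|\vph\circ\Ad u-\chi\|=\|\hat\vph-\hat\chi\|,
\end{equation}
and that a normal state $\eta$ on $Z$ is of the form $\hat\chi$ if and only if $\eta\circ\theta_s\geq e^{-s}\eta$ for all $s\geq0$. After conjugation by an isometry, which does not change $\hat\chi$, we may take $\chi$ to be faithful.

\begin{lem}\label{lem:mix}
Assume condition {\upshape(2)} of Theorem \ref{thm:weak}. Then there are a faithful normal state $\chi$ and $\gamma_n\in G$ such that $\|\chi\circ\gamma_n-\chi\|\to0$ and $\gamma_n(b)\to\chi(b)1$ $\sigma$-weakly for all $b\in B_\chi$.
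\end{lem}
\begin{proof}
\textbf{Step I}. We find $\chi$ such that $\hat\chi=\mu(d\,\cdot\,)$ for some $d\in A$, and $D_\chi(A)=\C$.

If $t_0=0$, then $A=\C$, and we take a faithful $\chi$ with $\hat\chi=\mu$. Suppose $t_0>0$, and let $z_0\in U(Z)$ be an eigenfunction for $t_0$. It generates $A$. Write $z_0=e^{it_0a}$ with $0\leq a<2\pi/t_0$. Then $a$ is uniformly distributed under $\mu$, and $\theta_{-s}(a)\leq a+s$ for $s\geq0$. Hence $d=e^{-a}/\mu(e^{-a})$ satisfies $\theta_{-s}(d)\geq e^{-s}d$, and there is a faithful $\chi$ with $\hat\chi=\mu(d\,\cdot\,)$.

The unitary $w=z_0h_\chi^{-it_0}$ is fixed by $\theta$, so it lies in $M$. For $j\in\Z$ we get
\[
D_\chi(z_0^j)=w^j\int_0^\infty e^{-s}e^{ijt_0s}\,ds=\frac{w^j}{1-ijt_0}.
\]
On the other hand, $\chi(D_\chi(z_0))=\mu(dz_0)=(1-it_0)^{-1}$. Thus $\chi(w)=1$, so $w=1$ and $D_\chi(A)=\C$.

\smallskip
\noindent\textbf{Step II}. We choose $\gamma_n$.

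Take $\beta_n\in G$ with $\mo(\beta_n)\to0$ weakly on $H_c$. If $t_0>0$, write $\mo(\beta_n)(z_0)=c_nz_0$, and pass to a subsequence along which $(c_n)$ converges. Replacing $\beta_n$ by $\beta_{m(n)}\beta_n^{-1}$ with $m(n)$ growing fast enough, we keep the weak convergence on $H_c$ and arrange that $c_n\to1$. In both cases $\mo(\beta_n)$ tends strongly to the identity on $L^2(A,\mu)$. Therefore
\[
\mo(\beta_n)(z)\to E_A(z)\quad\sigma\text{-weakly for all }z\in Z,
\]
where $E_A$ is the $\mu$-preserving expectation onto $A$. Moreover,
\[
(\chi\circ\beta_n^{-1})^\wedge=\mu(\mo(\beta_n)(d)\,\cdot\,)\to\hat\chi\quad\text{in norm}.
\]
By \eqref{eq:HS}, there are $u_n\in U(M)$ such that $\gamma_n=\Ad u_n\circ\beta_n$ satisfies $\|\chi\circ\gamma_n^{-1}-\chi\|\to0$. Equivalently, $\|\chi\circ\gamma_n-\chi\|\to0$.

\smallskip
\noindent\textbf{Step III}. We verify the convergence on $B_\chi$.

Let $z\in Z$. The functionals $\chi(y\,\cdot\,)$, $y\in M$, are dense in $M_*$. Hence \eqref{eq:Dcov} and Lemma \ref{lem:Dcont} show that
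\[
\gamma_n(D_\chi(z))-D_\chi(\mo(\beta_n)(z))\to0\quad\sigma\text{-weakly}.
\]
So $\gamma_n(D_\chi(z))$ tends to $D_\chi(E_A(z))$, which is a scalar by Step I. This scalar is $\chi(D_\chi(z))$, because $\chi\circ\gamma_n\to\chi$. Finally, $D_\chi(Z)$ is $\|\cdot\|_\chi$-dense in $B_\chi$, and $\|\gamma_n(x)\|_\chi\to\|x\|_\chi$ for all $x\in M$. The convergence therefore extends to $B_\chi$.
\end{proof}

\noindent$\bullet$ \textit{Proof of (2)$\Rightarrow$(1) in Theorem \ref{thm:weak} for type III$_0$ factors.}

Take $\chi$ and $(\gamma_n)$ as in Lemma \ref{lem:mix}. Let $\mathcal F$ be a finite subset of the unit ball of $M$, and let $\vep>0$. Take $\vph$ and $P$ as in Lemma \ref{lem:bicent}, and let $E$ be the $\vph$-preserving expectation onto $P'\cap M$. For $x\in\mathcal F$ we have $E(x)\in B_\chi$ and $|\chi(E(x))-\chi(x)|<2\vep$.

First choose $\gamma=\gamma_n$ such that $\|\chi\circ\gamma-\chi\|<\vep$ and
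\[
|\chi(y\gamma(E(x)))-\chi(y)\chi(E(x))|<\vep\quad\text{for all }x,y\in\mathcal F.
\]
Then use Lemma \ref{lem:average} to choose $u\in U(P)$ such that
\[
|\chi(y\gamma(uxu^*-E(x)))|<\vep\quad\text{for all }x,y\in\mathcal F.
\]
Since $\Ad u$ preserves $\vph$, the automorphism $\al=\gamma\circ\Ad u\in G$ satisfies
\[
\|\chi\circ\al-\chi\|<3\vep,\qquad|\chi(y\al(x))-\chi(y)\chi(x)|<4\vep\quad(x,y\in\mathcal F).
\]

Now let $\vep\to0$, and let $\mathcal F$ increase to a countable strongly* dense subset of the unit ball. We obtain $\al_n\in G$ such that $\chi\circ\al_n\to\chi$ in norm and $\chi(y\al_n(x))\to\chi(y)\chi(x)$ on that subset. By the Cauchy--Schwarz inequality, the latter convergence holds for all $x,y\in M$. Thus $\al_n(x)\to\chi(x)1$ $\sigma$-weakly for every $x\in M$, and $(\al_n)$ is weakly asymptotically abelian.
\hfill$\Box$

\subsection{McDuff factors and approximately inner sequences}

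\begin{cor}\label{cor:McDuff}
Let $M$ be a McDuff factor of type III, for instance a hyperfinite one. Then $M$ is weakly asymptotically abelian if and only if its flow of weights has an invariant normal state and $T(M)$ is cyclic.
\end{cor}
\begin{proof}
We have $M\cong M\otimes R_{0,1}$, where $R_{0,1}$ is the hyperfinite type II$_\infty$ factor. If $\beta\in\Aut(R_{0,1})$ scales the trace by $e^s$, then the canonical extension of $\id\otimes\beta$ is $\theta_s\otimes\beta$. Hence $\mo(\Aut(M))$ contains the flow $\theta|_Z$. This flow has no eigenvector in $H_c$, so it is weakly mixing there. Now apply Theorem \ref{thm:weak}.
\end{proof}

\begin{cor}\label{cor:appinner}
A factor $M\neq\C$ has a weakly asymptotically abelian sequence of approximately inner automorphisms if and only if it is of type II$_1$ or III$_\lambda$ with $0<\lambda\leq1$.
\end{cor}
\begin{proof}
By Corollaries \ref{cor:semifinite} and \ref{cor:inner}, we only have to exclude type III$_0$. Approximately inner automorphisms have trivial module \cite{CT}, so Theorem \ref{thm:weak} gives $H_c=0$ and $T(M)=t_0\Z$. Then $Z=A$ is generated by one eigenfunction, and the flow of weights is periodic or trivial.
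\end{proof}

\begin{rem}
On a hyperfinite factor, an automorphism has module $\theta_{\log r}$ if and only if it is approximately inner of rank $r$ in the sense of Masuda and Tomatsu \cite[Theorem 3.15]{MT}. Apply Theorem \ref{thm:weak} to the group of all automorphisms with module in $\theta_\R$. It shows that on a weakly asymptotically abelian hyperfinite type III$_0$ factor, each $\al_n$ can be taken approximately inner of some rank $r_n$. By Corollary \ref{cor:appinner}, rank one does not suffice.
\end{rem}

\end{document}
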